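\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[round]{natbib}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\newtheorem{corollary}{Corollary}
\newcommand{\eps}{\epsilon}
\newcommand{\opt}{\mathrm{OPT}}
\newcommand{\ex}{\mathrm{ex}}
\newcommand{\route}{\mathrm{Route}}
\newcommand{\splt}{\mathrm{Split}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cL}{\mathcal{L}}

\title{From Incremental Knapsack to Deadline TSP:\\
A Constant-Factor Approximation in Pseudo-Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
When the capacity consumed by an item in the incremental knapsack problem also depends on the item inserted before it, one obtains a routing problem with decaying profits, whose central case is deadline TSP. The best polynomial-time approximation ratio for deadline TSP has stood at $O(\log n)$ since 2004, even on unweighted graphs. A constant ratio has required time $n^{O(\log (n\Delta))}$, where distances are integers bounded by $\Delta$. We give a randomized $(4+\eps)$-approximation that runs in time polynomial in $n$ and $\Delta$, for arbitrary non-increasing profit functions. In particular, deadline TSP with polynomially bounded distances admits a constant-factor approximation in polynomial time. Our algorithm is an approximate dynamic program that stores a short list of disjoint solutions at each state. Either one of these solutions can replace the corresponding part of the optimal route, or a client on that part can be found by sampling from them. The same method gives a constant ratio for arbitrary distances when deadlines are stretched by a factor of $1+1/\mathrm{poly}(n)$, and a sublogarithmic ratio for orienteering with polynomially bounded time windows.
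\end{abstract}

\section{Introduction}

Many planning problems ask for an order in which to carry out tasks that lose value while they wait. A basic example is the incremental knapsack problem, where items enter a knapsack of growing capacity and earn a profit in every period that they spend inside it. \citet{AS20} gave a polynomial-time approximation scheme for this problem, based on approximate dynamic programming. \citet{FSZ23} allowed each item its own profit function and recast the problem as single-machine sequencing. In both models, a task consumes the same amount of the resource wherever it appears in the sequence. This assumption fails when moving from one task to the next involves a setup or a trip.

\paragraph{Deadline TSP.} With metric setup costs, the sequencing problem becomes \emph{monotone-reward TSP}. A vehicle leaves a root at time $0$ and visits clients in a metric space. Each client pays a profit that is non-increasing in the time of the visit, and the goal is to maximize the total profit. Incremental knapsack is a special case in which the metric is a star; see Section~\ref{sec:connections}. In \emph{deadline TSP}, each client pays a fixed profit if it is reached by its deadline, and nothing otherwise. When all deadlines coincide, we obtain the \emph{orienteering} problem.

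\paragraph{Previous work.} The main results on these problems are as follows. Here $n$ is the number of clients, and $\Delta$ is the largest distance when distances are integers.
\begin{itemize}
\item \emph{Hardness.} Orienteering is APX-hard \citep{BCKLMM07}. Unless $\mathrm{P}=\mathrm{NP}$, a constant ratio is therefore the most one can hope for in general metrics.

\item \emph{Polynomial time.} \citet{BCKLMM07} gave the first constant ratio for orienteering, and \citet{CKP12} reached $2+\eps$. For deadline TSP, \citet{BBCM04} gave an $O(\log n)$-approximation. They also obtained the ratio $O(\log(1/\delta))$ when deadlines may be stretched by a factor of $1+\delta$. When clients have both release times and deadlines, the known ratios are $O(\log^2 n)$ in general \citep{BBCM04} and $O(\log H)$ for integer time windows within $[0,H]$ \citep{CKP12}.

\item \emph{Superpolynomial time.} \citet{FS21} gave a $(7.63+\eps)$-approximation for deadline TSP and monotone-reward TSP, running in time $n^{O(\log(n\Delta))}$. Their algorithm enumerates $O(\log(n\Delta))$ clients of an optimal route and joins them by orienteering paths.

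\item \emph{Special cases.} A constant ratio is known for a fixed number of distinct time windows \citep{CK04}. \citet{RS24} gave quasi-polynomial approximation schemes for deadline TSP in doubling metrics and graphs of bounded treewidth, with suitably bounded integer distances.
\end{itemize}

\paragraph{Research questions.} To our knowledge, no polynomial-time algorithm has improved on the $O(\log n)$ ratio for deadline TSP, even for the shortest-path metric of an unweighted graph. \citet{FS21} raised the question of whether a constant ratio can be attained in polynomial time.

The main obstacle also appears in incremental knapsack. A dynamic program that builds a solution piece by piece must not collect the same profit twice, yet it cannot afford to remember what it has collected. \citet{AS20} overcame this difficulty by showing that different clusters of time periods can be given disjoint ranges of profit classes. No such separation is known for routing, where a client with a late deadline may be attractive to many pieces of the route.

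\subsection{Our contributions}

We answer the above question affirmatively for all metrics with polynomially bounded integer distances. The next theorem improves on the result of \citet{FS21} in both ratio and running time, at the price of randomization. Throughout, a $\beta$-approximation earns at least $\opt/\beta$ with probability at least $1/2$. This probability can be amplified by repetition.

\begin{theorem}\label{thm:main}
For every fixed $\eps>0$, monotone-reward TSP, and in particular deadline TSP, admits a randomized $(4+\eps)$-approximation whose running time is polynomial in the input size and in $\Delta$.
\end{theorem}

This running time is pseudo-polynomial. For distances given in binary, we obtain the same ratio with an inverse-polynomial stretch of the deadlines. For such a stretch, the bound of \citet{BBCM04} is $O(\log n)$.

\begin{theorem}\label{thm:stretch}
Fix $\eps>0$. Given a deadline TSP instance and $\delta>0$, one can compute in randomized time polynomial in the input size and in $1/\delta$ a route that, with probability at least $1/2$, earns $\opt/(4+\eps)$ or more when all deadlines are multiplied by $1+\delta$. Here $\opt$ refers to the original deadlines.
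\end{theorem}

The method also improves the logarithmic ratio for time windows.

\begin{theorem}\label{thm:windows}
Orienteering with integer distances and integer time windows within $[0,H]$, where $H\ge 4$, admits a randomized $O(\log H/\log\log H)$-approximation whose running time is polynomial in the input size and in $H$.
\end{theorem}

We prove Theorem~\ref{thm:main} in two steps, and derive the other two theorems in Appendix~\ref{app:proofs}.

\paragraph{Routes with few legs.} Informally, a \emph{leg} is a piece of a route whose clients remain on time however the piece is rearranged between its endpoints. Optimizing a single leg is an orienteering problem. A route with $K$ legs can be approximated by enumerating their endpoints, but this takes $n^{\Theta(K)}$ time. In Section~\ref{sec:few}, we replace the enumeration by sampling, at a cost of $2^{O(K\log^4K)}$ times a polynomial. More generally, we turn any $\alpha$-approximation for $k$ legs into a roughly $(\alpha+1)$-approximation for $kK$ legs. This is the main new ingredient of the paper.

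\paragraph{General instances.} In Section~\ref{sec:general}, we use a nearly lossless form of the decomposition of \citet{FS21} to show that $O(\log(n\Delta))$ legs suffice. We then apply the preceding result twice, with $K=O(\sqrt{\log(n\Delta)})$. Each application takes pseudo-polynomial time and adds about $1$ to the orienteering ratio of $2+\eps$.

\subsection{Problem formulation}\label{sec:formulation}

An instance of monotone-reward TSP consists of a root $r$ and $n\ge2$ clients. The distances $d(x,y)\in\{0,\ldots,\Delta\}$, where $\Delta\ge1$, are symmetric and satisfy the triangle inequality. Distinct points may be at distance zero. Each client $v$ has a non-negative, non-increasing profit function $\varphi_v$ that can be evaluated in polynomial time.

A route starts at $r$ at time $0$ and visits a sequence of distinct clients at unit speed. It earns $\varphi_v(t)$ for reaching $v$ at time $t$, and $\opt$ is the maximum total profit. In deadline TSP, $\varphi_v(t)$ equals $p_v$ for $t\le D_v$ and $0$ afterwards, where $D_v$ is an integer. In orienteering with time windows, the vehicle may wait, and it earns $p_v$ if it is at $v$ at some time in $[R_v,D_v]$.

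All logarithms are to base $2$. We assume that $1/\eps\ge2$ is an integer, and hidden constants may depend on $\eps$. We rely on one external result.

\begin{lemma}[\citealp{CKP12}]\label{lem:orient}
For every fixed $\eps>0$, the following can be done in polynomial time. Given points $a$ and $b$, a length budget of at least $d(a,b)$, and a set $C$ of points, find an $a$--$b$ path within the budget that visits at least $1/(2+\eps)$ times as many points of $C$ as any such path.
\end{lemma}

\subsection{Connections to other problems and techniques}\label{sec:connections}

\paragraph{Incremental knapsack with setup costs.} Consider items with profits $p_i$ and integer weights $w_i$, and periods with capacities $W_1\le\cdots\le W_T$ and coefficients $\lambda_1,\ldots,\lambda_T\ge0$. Suppose that inserting $j$ right after $i$ consumes $\sigma(i,j)+w_j$ units of capacity, where $\sigma$ is an integer metric on the items and an initial position $r$. Let $w_r=0$, and set
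\[
d(i,j)=w_i+2\sigma(i,j)+w_j\quad(i\ne j),\qquad
\varphi_i(x)=p_i\sum_{t:\,2W_t\ge x+w_i}\lambda_t .
\]
If $U_i$ units have been consumed once $i$ is inserted, then the corresponding route reaches $i$ at time $2U_i-w_i$. There it earns $p_i\sum_{t:W_t\ge U_i}\lambda_t$, which is the incremental knapsack profit of $i$. The model of \citet{AS20} is the case $\sigma\equiv0$. Theorem~\ref{thm:main} applies to every metric $\sigma$.

\paragraph{Sources of our techniques.} From \citet{AS20} we take the inverse view of a subproblem: use no more of the resource than a reference solution does, and accept some loss in profit. Their clustering argument is also behind Theorem~\ref{thm:stretch}. Greedy concatenation of paths, with its additive loss of $1$ in the ratio, follows \citet{CK04} and \citet{CP05}. The dichotomy between many disjoint solutions and a small hitting set is familiar from sunflowers \citep{ER60} and representative families \citep{Monien85}. Our use of it is to sample, from the hitting set, a point at which the unknown optimal route can be cut.

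\section{Approximating Routes with Few Legs}\label{sec:few}

In this section, every client $v$ has unit profit and a time window $[R_v,D_v]$, and all times are integers in $[0,H]$. For Theorem~\ref{thm:main}, only the case $R_v=0$ is needed.

\subsection{Legs, plans, and oracles}

\paragraph{Walks and legs.} A \emph{stop} is a pair $(x,t)$ consisting of a point and a time. A \emph{walk} is a sequence of stops $(x_i,t_i)$ with $t_{i+1}\ge t_i+d(x_i,x_{i+1})$. It \emph{serves} $v$ if it has a stop $(v,t)$ with $t\in[R_v,D_v]$. A \emph{leg} is a contiguous part of a walk. A leg from $(a,\tau)$ to $(b,t)$ \emph{secures} $v$ if it stops at $v$ and
\begin{equation}\label{eq:secure}
\tau+d(a,v)\ge R_v \qquad\text{and}\qquad t-d(v,b)\le D_v .
\end{equation}
We use two consequences of the triangle inequality.
\begin{enumerate}[label=(L\arabic*)]
\item If \eqref{eq:secure} holds, then every walk from $(a,\tau)$ to $(b,t)$ that stops at $v$ serves $v$.
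\item If a leg secures $v$, then so does every contiguous part of it that stops at $v$. Indeed, if the part runs from $(a',\tau')$ to $(b',t')$, then $\tau'+d(a',v)\ge\tau+d(a,v)$ and $t'-d(v,b')\le t-d(v,b)$.
\end{enumerate}

\paragraph{Plans and oracles.} A \emph{plan} consists of a walk, a collection of disjoint legs of this walk, and a set $S$ of clients, each secured by one of these legs. The legs need not cover the walk.

A \emph{$(k,\alpha)$-oracle} is a randomized algorithm that receives an instance, a set $C$ of clients, and two stops $(a,\tau)$ and $(b,t)$ with $t\ge\tau+d(a,b)$. It always returns a walk from $(a,\tau)$ to $(b,t)$. With probability at least $1/2$, this walk serves at least $Q/\alpha$ clients of $C$. Here $Q$ is the maximum of $|S|$ over all plans from $(a,\tau)$ to $(b,t)$ with at most $k$ legs and with $S\subseteq C$.

\begin{lemma}\label{lem:oneleg}
There is a polynomial-time $(1,2+\eps)$-oracle, where the polynomial is in $n$ and $H$.
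\end{lemma}
\begin{proof}
Enumerate the first and last stops $(a',\tau')$ and $(b',t')$ of the leg, such that $(a,\tau)$, $(a',\tau')$, $(b',t')$, $(b,t)$ is a walk. For each choice, apply Lemma~\ref{lem:orient} to $a'$ and $b'$, with budget $t'-\tau'$, and with the clients of $C$ that satisfy \eqref{eq:secure} for these two stops. By (L1), every such client on the resulting path is served. Return the best walk found.
\end{proof}

The rest of this section proves the following theorem.

\begin{theorem}\label{thm:amplify}
Fix $\alpha\ge1$ and $\eps>0$. For all integers $k\ge1$ and $K\ge2$, a $(k,\alpha)$-oracle can be turned into a $(kK,\frac{\alpha+1}{1-\eps})$-oracle. The new oracle uses $2^{O(K\log^4K)}\cdot(nH)^{O(1)}$ elementary operations and calls to the given one. Each call is on an instance with $O(nK\log^2K)$ clients and the same $H$.
\end{theorem}

\subsection{Preliminaries: Masses and parameters}

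Let $\kappa\ge2$ be the least integer with $\log(32\kappa^2K/\eps)\le\eps\kappa/2$, and put
\[
q_0=16\kappa^2,\qquad M=\frac{2q_0K}{\eps},\qquad B=\lceil 2(\alpha+1)M\rceil .
\]
Then $\kappa=O(\log K)$, $M=O(K\log^2K)$, and $\log M\le\eps\kappa/2$.

Consider a query to the new oracle, and let $Q$ be the number of clients in a best plan with at most $kK$ legs. We may assume that $Q\ge1$, and that $Q$ is known, by trying all values. We replace each client of $C$ by $M$ copies with the same location and window, and let $C$ denote the set of copies from now on. The \emph{mass} of $A\subseteq C$ is $\mu(A)=|A|/Q$. The best plan can stop at all copies of a client at once, so its client set has mass exactly $M$. It suffices to serve a mass of $(1-\eps)M/(\alpha+1)$, since these copies belong to at least $(1-\eps)Q/(\alpha+1)$ original clients.

For integers $1\le q\le M$ and $0\le j\le K-1$, we define a target and a list length,
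\[
g(q,j)=q-q_0j-\frac{q\log q}{\kappa}-1
\qquad\text{and}\qquad
m(q)=B^{1+\lfloor\log(M/q)\rfloor}.
\]
The function $m$ is non-increasing, and our choices give
\begin{equation}\label{eq:params}
g(M,K-1)\ge(1-\eps)M,\qquad m(M)=B,\qquad m(q')\ge B\cdot m(q)\ \text{ whenever } q'\le q/2 .
\end{equation}
Finally, let $\rho=1/(2m(1)M^3)$, so that $\log(1/\rho)=O(\log^2K)$.

\subsection{The approximate dynamic program}

\paragraph{States.} A state is a tuple $s=(a,\tau,b,q,j)$, where $a$ and $b$ are points, $\tau$ is a time, $1\le q\le M$, and $0\le j\le K-1$. We call the integer $q$ the mass of the state. A plan \emph{fits} $s$ if it starts at $(a,\tau)$, ends at the point $b$, has at most $k(j+1)$ legs, and has a client set $S\subseteq C$ with $\mu(S)=q$.

An \emph{output} for $s$ is a pair $(\cW,A)$, where $\cW$ is a walk from $(a,\tau)$ to the point $b$, and $A\subseteq C$ is a set of clients served by $\cW$ with $\mu(A)\le q$. A state does not specify an end time. We aim for outputs that end no later than the unknown plan with which they compete, so that times never have to be guessed.

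\paragraph{Credit.} Let $Y\subseteq C$ be a set of clients that have already been counted. Let $X\subseteq C$ be a further set, unknown to the algorithm, which the reader may think of as the clients of the entire optimal plan. We compare a set $A\subseteq C\setminus Y$ with the client set $S$ of a plan through the \emph{credit}
\[
\Phi(A;S,X,Y)=\alpha\,\mu(A)+\mu(A\setminus X)+\mu\big(S\cap(Y\cup A)\big).
\]
Credit is superadditive under concatenation of walks, as we verify below. For $X=S$, it reduces to
\begin{equation}\label{eq:identity}
\Phi(A;S,S,Y)=(\alpha+1)\mu(A)+\mu(S\cap Y).
\end{equation}
These two properties keep the greedy loss from accumulating over the levels of the program.

\paragraph{Lists.} A state is \emph{composite} if $j\ge1$ and $q>q_0$. Each composite state $s$ stores a list $\cL_s$ of at most $m(q)$ outputs $(\cW,E)$. Their sets $E$ are pairwise disjoint, and each satisfies
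\begin{equation}\label{eq:entry}
(\alpha+1)\mu(E)\ge g(q,j)+1 .
\end{equation}
Let $Z_s$ be the union of these sets, so that $\mu(Z_s)\le m(1)M$. The list is \emph{sound} if every plan $\cP$ that fits $s$, with client set $S$, satisfies at least one of the following conditions.
\begin{enumerate}[label=(\roman*)]
\item \emph{Replacement:} $\cL_s$ has $m(q)$ entries, and all of them end no later than $\cP$.
\item \emph{Hitting:} $\mu(S\cap Z_s)\ge5\kappa$.
\end{enumerate}
Under (i), some entry nearly avoids any given set of moderate mass. Under (ii), a random client of $Z_s$ lies on $\cP$ with a probability that is bounded below independently of $n$. We first explain how sound lists are used, and then how they are built.

\subsection{Extracting a walk from the lists}

The randomized procedure $\route(s,Y)$ distinguishes three cases.
\begin{enumerate}
\item \emph{$j=0$.} Draw $h$ uniformly from $\{0,\ldots,q\}$. For $t=\tau+d(a,b),\ldots,H$ in this order, call the given oracle on $C\setminus Y$ with the stops $(a,\tau)$ and $(b,t)$. Stop at the first walk that serves a mass of at least $h/\alpha$ in $C\setminus Y$. Return this walk and the clients of $C\setminus Y$ that it serves, truncated to mass $q$ if necessary.

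\item \emph{$j\ge1$ and $q\le q_0$.} Return the direct walk from $(a,\tau)$ to $(b,\tau+d(a,b))$, with the empty set.

\item \emph{$s$ is composite.} Toss a fair coin. On heads, draw a uniform entry $(\cW,E)$ of $\cL_s$, and return $(\cW,E\setminus Y)$. On tails, draw $c\in Z_s$, $q_1\in\{1,\ldots,q-2\}$, and $j_1\in\{0,\ldots,j\}$ uniformly and independently, and return $\splt(s,Y,c,q_1,j_1)$.
\end{enumerate}
The procedure $\splt(s,Y,c,q_1,j_1)$ sets $q_2=q-1-q_1$ and $j_2=j-j_1$, and computes
\[
(\cW_1,A_1)=\route\big((a,\tau,c,q_1,j_1),\,Y\big),\qquad
(\cW_2,A_2)=\route\big((c,\tau',b,q_2,j_2),\,Y\cup A_1\big),
\]
where $\tau'$ is the end time of $\cW_1$. It returns the concatenation of the two walks, with the set $A_1\cup A_2$.

An execution aborts if one of its steps cannot be carried out. Otherwise, it returns an output for $s$ whose set is disjoint from $Y$. Since $q_1+q_2=q-1$, an execution makes at most $q$ calls to $\route$ in total.

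\begin{lemma}\label{lem:route}
Let $s=(a,\tau,b,q,j)$, and suppose that the lists of all composite states of mass at most $q$ are sound. Let $\cP$ be a plan that fits $s$, with client set $S$, and let $X,Y\subseteq C$ satisfy
\begin{equation}\label{eq:light}
(\alpha+1)\big(\mu(X\cup Y)+q\big)\le m(q).
\end{equation}
With probability at least $\rho^{2q+1}$, $\route(s,Y)$ returns an output $(\cW,A)$ that ends no later than $\cP$ and has $\Phi(A;S,X,Y)\ge g(q,j)$.
\end{lemma}

We isolate the inductive step, which is needed again for building the lists. Given a plan, designate for each client of $S$ one stop at this client in a leg that secures it, and order $S$ by these stops. For $c\in S$, let $\pi(c)$ be the mass of the clients up to and including $c$. Thus $\pi$ takes each multiple of $1/Q$ in $(0,\mu(S)]$ exactly once.

\begin{claim}\label{clm:split}
Let $\cP$ fit $s=(a,\tau,b,q,j)$, with client set $S$. Suppose that all lists of mass below $q$ are sound, and that Lemma~\ref{lem:route} holds for states of mass below $q$. Let $c\in S$ be such that $q_1=\lfloor\pi(c)\rfloor$ and $q_2=q-1-q_1$ are positive, and let $X,Y\subseteq C$ satisfy
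\begin{equation}\label{eq:light2}
(\alpha+1)\big(\mu(X\cup Y)+q\big)\le \min\{m(q_1),m(q_2)\}.
\end{equation}
Then there is $j_1\in\{0,\ldots,j\}$ such that, with probability at least $\rho^{2q}$, $\splt(s,Y,c,q_1,j_1)$ returns an output $(\cW,A)$ that ends no later than $\cP$ and has
\[
\Phi(A;S,X,Y)\ge g(q,j)+\frac{\min\{q_1,q_2\}}{\kappa}-2 .
\]
\end{claim}
\begin{proof}
Cut $\cP$ at the designated stop $(c,t_c)$, and let both parts keep this stop. Give the clients up to $c$ to the first part and the remaining clients to the second. By (L2), both parts are plans. Their masses are $\pi(c)\ge q_1$ and $q-\pi(c)\ge q_2$. After dropping clients, we have plans $\cP_1$ and $\cP_2$ with disjoint client sets $S_1,S_2\subseteq S$ of masses $q_1$ and $q_2$.

Suppose that the cut falls in the $\ell$-th leg, and let $j_1=\lceil\ell/k\rceil-1\le j$. Then $\cP_1$ has $\ell\le k(j_1+1)$ legs. Since $\ell\ge kj_1+1$, the plan $\cP_2$ has at most $k(j+1)-\ell+1\le k(j_2+1)$ legs.

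The plan $\cP_1$ fits $(a,\tau,c,q_1,j_1)$, and \eqref{eq:light2} implies \eqref{eq:light} for the first call. Hence, with probability at least $\rho^{2q_1+1}$, this call ends at a time $\tau'\le t_c$ and has $\Phi(A_1;S_1,X,Y)\ge g(q_1,j_1)$. Condition on any such outcome. Once we prepend the stop $(c,\tau')$, the plan $\cP_2$ fits $(c,\tau',b,q_2,j_2)$. Moreover, $\mu(X\cup Y\cup A_1)+q_2\le\mu(X\cup Y)+q$, so \eqref{eq:light} holds for the second call as well. With probability at least $\rho^{2q_2+1}$, this call ends no later than $\cP$ and has $\Phi(A_2;S_2,X,Y\cup A_1)\ge g(q_2,j_2)$.

Both events occur with probability at least $\rho^{2q_1+2q_2+2}=\rho^{2q}$. Since $A_1\cap A_2=\emptyset$ and $S_1\cap S_2=\emptyset$, we then have
\begin{align*}
\Phi(A_1\cup A_2;S,X,Y)&\ge\Phi(A_1;S_1,X,Y)+\Phi(A_2;S_2,X,Y\cup A_1)\\
&\ge g(q_1,j_1)+g(q_2,j_2)\\
&=g(q,j)-2+\frac{q\log q-q_1\log q_1-q_2\log q_2}{\kappa}.
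\end{align*}
The last numerator is at least $q_1\log(q/q_1)+q_2\log(q/q_2)$. This is at least $\min\{q_1,q_2\}$, because $\min\{q_1,q_2\}\le q/2$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:route}]
We use induction on $q$, following the three cases of the procedure.

\smallskip\noindent\emph{Case 1.} With probability at least $1/(2(M+1))\ge\rho$, we draw $h=\lfloor\mu(S\setminus Y)\rfloor$, and the oracle call for the end time of $\cP$ succeeds if it is reached. As $\cP$ has at most $k$ legs, the loop then stops by that time. The credit is at least $h+\mu(S\cap Y)\ge q-1\ge g(q,0)$.

\smallskip\noindent\emph{Case 2.} The direct walk ends no later than $\cP$, and $g(q,j)<0$.

\smallskip\noindent\emph{Case 3, under condition (i).} The $m(q)$ entries are disjoint. By \eqref{eq:light}, one of them has $\mu(E\cap(X\cup Y))\le1/(\alpha+1)$. This entry is chosen with probability $1/(2m(q))\ge\rho$, and it ends no later than $\cP$. By \eqref{eq:entry}, the credit of $A=E\setminus Y$ is at least
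\[
(\alpha+1)\,\mu\big(E\setminus(X\cup Y)\big)\ \ge\ (\alpha+1)\mu(E)-1\ \ge\ g(q,j).
\]

\smallskip\noindent\emph{Case 3, under condition (ii).} Call $c\in S$ \emph{central} if $2\kappa\le\pi(c)\le q-2\kappa-1$. The other clients of $S$ have a total mass of at most $4\kappa+1$. Hence the central clients in $Z_s$ have mass at least $\kappa-1\ge1$. With probability at least
\[
\frac12\cdot\frac1{m(1)M}\cdot\frac1M\cdot\frac1K\ \ge\ \rho,
\]
we toss tails, draw a central client $c$, and draw the values $q_1$ and $j_1$ that Claim~\ref{clm:split} associates with $c$. Condition~\eqref{eq:light2} follows from \eqref{eq:light}, since $m$ is non-increasing. Centrality gives $\min\{q_1,q_2\}\ge2\kappa$. The claim therefore yields an output that ends no later than $\cP$ and has credit at least $g(q,j)$, with overall probability at least $\rho\cdot\rho^{2q}$.
\end{proof}

\subsection{Constructing the lists}

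We process the composite states by increasing mass. For $s=(a,\tau,b,q,j)$, we start with an empty list and a clock $t=0$. While $|\cL_s|<m(q)$ and $t\le H$, we perform the following \emph{round}, in which $Z$ denotes the union of the sets currently on the list.
\begin{enumerate}
\item Run $\lceil nMK\rho^{-2M}\ln(4\Gamma)\rceil$ independent trials. Each trial draws $c\in C$ and $j_1\in\{0,\ldots,j\}$ uniformly, and executes $\splt(s,Z,c,\lfloor q/2\rfloor,j_1)$.
\item If some trial returns an output that ends by time $t$ and satisfies \eqref{eq:entry}, append one such output to $\cL_s$. Otherwise, increase $t$ by one.
\end{enumerate}
Here $\Gamma$ is the number of states times $H+1+m(1)$, which bounds the total number of rounds. The trials consult only lists of mass at most $q/2$, which have already been built. Their sets avoid $Z$, so the entries of $\cL_s$ are disjoint.

\begin{lemma}\label{lem:sound}
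With probability at least $3/4$, all lists are sound.
\end{lemma}
\begin{proof}
Call a round \emph{faulty} if it appends nothing, although some plan that fits $s$ ends by time $t$ and has $\mu(S\cap Z)<5\kappa$.

Suppose that no round for $s$ is faulty, and let $\cP$ be a plan that fits $s$ and ends at time $t^*\le H$. If the clock never exceeds $t^*$, then the loop stops with a full list whose entries all end by $t^*$, which is condition (i). Otherwise, some round with $t=t^*$ appends nothing. This round is not faulty, so $\mu(S\cap Z_s)\ge\mu(S\cap Z)\ge5\kappa$, which is condition (ii). Thus $\cL_s$ is sound.

It remains to show that, given any history without faulty rounds, the next round is faulty with probability at most $1/(4\Gamma)$. Under such a history, all lists of mass below $q$ are sound. Fix a plan $\cP$ that fits $s$, ends by time $t$, and has $\mu(S\cap Z)<5\kappa$. If there is no such plan, the round cannot be faulty.

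We apply Claim~\ref{clm:split} with $X=S$, $Y=Z$, and the client $c\in S$ with $\pi(c)=\lfloor q/2\rfloor$. Both $q_1$ and $q_2$ lie in $[q/2-1,q/2]$. Since $q>16\kappa^2$, both are at least $7\kappa^2$. The list has fewer than $m(q)$ entries, each of mass at most $q$, so by \eqref{eq:params},
\[
(\alpha+1)\big(\mu(S\cup Z)+q\big)\le(\alpha+1)\big(m(q)+1\big)q\le B\cdot m(q)\le\min\{m(q_1),m(q_2)\}.
\]
This is condition~\eqref{eq:light2}. A trial draws $c$ and the appropriate $j_1$ with probability at least $1/(nMK)$. Given these draws, with probability at least $\rho^{2M}$, its output ends by time $t$ and has credit at least $g(q,j)+7\kappa-2$. In this event, \eqref{eq:identity} gives
\[
(\alpha+1)\mu(A)\ \ge\ g(q,j)+7\kappa-2-5\kappa\ \ge\ g(q,j)+1,
\]
so the output satisfies \eqref{eq:entry}. By our choice of the number of trials, all of them fail with probability at most $1/(4\Gamma)$.
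\end{proof}

\subsection{Analysis: Approximation ratio and running time}

We now complete the proof of Theorem~\ref{thm:amplify}. Given a query with stops $(a,\tau)$ and $(b,t)$, the new oracle builds all lists and runs $\route((a,\tau,b,M,K-1),\emptyset)$ independently $\lceil2\rho^{-(2M+1)}\rceil$ times. It does so for every candidate value of $Q$. Among the resulting walks that end by time $t$, and the direct walk, it returns one that serves the most queried clients, with the stop $(b,t)$ appended.

\paragraph{Approximation ratio.} For the correct $Q$, the best plan fits $(a,\tau,b,M,K-1)$. With $X=S$ and $Y=\emptyset$, condition~\eqref{eq:light} reads $2(\alpha+1)M\le B$, which holds. If all lists are sound, then by Lemma~\ref{lem:route}, with probability at least $1-e^{-2}>3/4$, some run ends by time $t$ with credit at least $g(M,K-1)$. By \eqref{eq:params} and \eqref{eq:identity}, this run has $(\alpha+1)\mu(A)\ge(1-\eps)M$, as required. By Lemma~\ref{lem:sound}, the overall success probability is at least $1/2$.

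\paragraph{Running time.} There are $O(n^2HM^3K)$ states, and each has at most $H+1+m(1)$ rounds. Each trial, and each final run, makes at most $M$ calls to $\route$ and at most $M(H+1)$ calls to the given oracle. The total number of operations and calls is therefore
\[
\rho^{-O(M)}\cdot(nH)^{O(1)}=2^{O(K\log^4K)}\cdot(nH)^{O(1)} .
\]
Each call involves at most $nM=O(nK\log^2K)$ clients. \qed

\section{Approximating General Instances}\label{sec:general}

\subsection{Overview}

A near-optimal route may need logarithmically many legs, which is slightly too many for a single application of Theorem~\ref{thm:amplify}. Two applications suffice.

\begin{corollary}\label{cor:log}
Fix $\eps>0$, and let $H\ge2$ and $k=O(\log H)$. There is a $(k,4+\eps)$-oracle that runs in time $(nH)^{O(1)}$.
\end{corollary}
\begin{proof}
Let $K=\max\{2,\lceil\sqrt k\rceil\}$. Start with the $(1,2+\eps)$-oracle of Lemma~\ref{lem:oneleg}, and apply Theorem~\ref{thm:amplify} twice. The result is an oracle for $K^2\ge k$ legs, with ratio
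\[
\frac{1}{1-\eps}\left(\frac{3+\eps}{1-\eps}+1\right)\le\frac{4+\eps}{(1-\eps)^2}.
\]
Since $K\log^4K=o(\log H)$, each application multiplies the running time by $(nH)^{O(1)}$. Rescaling $\eps$ completes the proof.
\end{proof}

It remains to reduce general profit functions to unit profits with deadlines, and to exhibit a near-optimal plan with $O(\log H)$ legs.

\subsection{Reduction to unit profits}\label{sec:unit}

Let $H=n\Delta$, which bounds the length of every route. Let $p_{\max}=\max_v\varphi_v(d(r,v))\le\opt$, which we may assume to be positive, and put $u=\eps p_{\max}/n$. For every client $v$ and every integer $1\le i\le\varphi_v(d(r,v))/u$, we create a unit-profit client at the location of $v$. Its release time is $0$, and its deadline is the largest integer $t\le H$ with $\varphi_v(t)\ge iu$. This creates at most $n^2/\eps$ clients.

A visit to the location of $v$ at a time $t\in[d(r,v),H]$ is on time for exactly $\lfloor\varphi_v(t)/u\rfloor$ of the clients created for $v$. Hence the optimal route gives a walk from $(r,0)$ that serves $N$ new clients, where
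\begin{equation}\label{eq:N}
uN\ \ge\ \opt-nu\ \ge\ (1-\eps)\opt .
\end{equation}
Conversely, consider a walk from $(r,0)$ that serves $N'$ new clients. Keep only its first visit to each original client, and remove all waiting. No visit becomes later, so the resulting route earns at least $uN'$.

\subsection{Near-optimal plans with logarithmically many legs}

For a walk $(v_0,t_0),\ldots,(v_N,t_N)$ and indices $i\le i'$, the \emph{excess} of the interval $[i,i']$ is
\[
\ex(i,i')=t_{i'}-t_i-d(v_i,v_{i'}).
\]
This notion goes back to \citet{BCKLMM07}. By the triangle inequality, excess is non-negative and superadditive: $\ex(i,i'')\ge\ex(i,i')+\ex(i',i'')$ for $i\le i'\le i''$. In particular, it is monotone under inclusion of intervals.

The idea of the next lemma is due to \citet{FS21}. One cuts the walk into pieces of geometrically growing excess, and skips some of them to gain time for the later ones. We let the thresholds grow slowly, so that only an $\eps$-fraction of the stops is lost.

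\begin{lemma}\label{lem:segments}
Let $(v_0,t_0),\ldots,(v_N,t_N)$ be a walk with times in $[0,H]$, where $H\ge2$. There are $O(\log H)$ disjoint intervals $I\subseteq\{1,\ldots,N\}$, covering at least $(1-\eps)N$ indices, and integers $s_I\ge0$ with the following properties.
\begin{enumerate}[label=(\alph*)]
\item The excess of each interval $I$ is at most $s_I$.
\item Let $y$ be a non-negative integer or $\infty$. Keep only $(v_0,t_0)$ and the stops in the intervals, and move the stops of each $I$ earlier by $\min\{s_I,y\}$. The result is a walk.
\end{enumerate}
\end{lemma}
\begin{proof}
Assume that $N\ge1$. Put $\theta_h=2^{\lfloor\eps h\rfloor}$ and $i_0=1$. For $h=0,1,\ldots$, let $i_{h+1}$ be the least index $i>i_h$ with $\ex(i_h,i)\ge\theta_h$, and let segment $h$ be $[i_h,i_{h+1}-1]$. If there is no such index, segment $h$ is $[i_h,N]$, and it is the last one. Segment $h$ has excess at most $\theta_h-1$. Every segment but the last has $\theta_h\le H$, so there are at most $(\log H+1)/\eps+1$ segments.

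\emph{Phase} $f$ consists of the segments with $\theta_h=2^f$. Every phase but the last has exactly $1/\eps$ segments, and we delete one of them with the fewest indices. This removes at most $\eps N$ indices. The remaining segments are our intervals.

Let $s_I$ be the sum of $\theta_h$ over the deleted segments that precede $I$. If $I$ belongs to phase $f$, then $s_I\ge\sum_{f'<f}2^{f'}=2^f-1$, which proves (a).

For (b), let $i<i'$ be consecutive remaining indices, with shifts $s\le s'$, where index $0$ has shift $0$. The indices strictly between them form zero or more deleted segments, whose thresholds sum to $s'-s$. Each such segment $h$ has $\ex(i_h,i_{h+1})\ge\theta_h$ and $[i_h,i_{h+1}]\subseteq[i,i']$. By superadditivity,
\[
\ex(i,i')\ \ge\ s'-s\ \ge\ \min\{s',y\}-\min\{s,y\}.
\]
Hence the two shifted stops are still at least $d(v_i,v_{i'})$ apart in time.
\end{proof}

\subsection{Analysis}

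\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take the walk behind \eqref{eq:N}, reduced to $(v_0,t_0)=(r,0)$ and one timely stop at each of its $N$ clients. Apply Lemma~\ref{lem:segments} with $y=\infty$, and regard each interval as a leg of the shifted walk. Let $I$ be an interval with last index $e$, and let $i\in I$. The leg ends at time $t_e-s_I$, and
\begin{equation}\label{eq:shift}
(t_e-s_I)-d(v_i,v_e)\ =\ t_i+\ex(i,e)-s_I\ \le\ t_i\ \le\ D_{v_i}.
\end{equation}
Since all release times are zero, the leg secures $v_i$. We thus have a plan that starts at $(r,0)$, has $O(\log H)$ legs, and secures at least $(1-\eps)N$ clients.

Our algorithm calls the oracle of Corollary~\ref{cor:log} on the set of all unit-profit clients, from $(r,0)$ to every possible last stop. It converts the best walk into a route as in Section~\ref{sec:unit}. With probability at least $1/2$, the call for the last stop of the above plan succeeds. By \eqref{eq:N}, the route then earns at least
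\[
\frac{(1-\eps)uN}{4+\eps}\ \ge\ \frac{(1-\eps)^2}{4+\eps}\cdot\opt .
\]
The running time is polynomial in the input size and in $H=n\Delta$. Rescaling $\eps$ proves the theorem.
\end{proof}

\section{Concluding Remarks}

\paragraph{The role of orienteering.} The proof of Theorem~\ref{thm:main} uses Lemma~\ref{lem:orient} only as a black box. Any constant ratio $\alpha$ for orienteering between two given points therefore yields the ratio $\alpha+2+\eps$ for monotone-reward TSP, in pseudo-polynomial time.

\paragraph{Open questions.} We have not obtained a constant ratio with exact deadlines in time polynomial in $n$ and $\log\Delta$, and this question remains open. The parameter $\Delta$ enters our algorithm twice: through the start times in the state space, and through the number of legs. It would also be interesting to derandomize the sampling step, and to determine whether time windows admit a constant ratio.

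\appendix
\section{Additional Proofs}\label{app:proofs}

In both proofs, each randomized subroutine is repeated often enough that all of them succeed together with probability at least $1/2$.

\subsection{Proof of Theorem~\ref{thm:stretch}}

We may assume that $\delta\le1/2$, and it suffices to obtain a stretch of $1+9\delta$. We delete every client with $d(r,v)>D_v$. The remaining clients with $D_v=0$ are served at the outset, at no cost.

\paragraph{Clustering deadlines.} Following \citet{AS20}, let class $i\ge0$ consist of the clients with $\delta^{-i}\le D_v<\delta^{-i-1}$. For some residue $\xi$, deleting the classes with $i\equiv\xi\pmod{1/\eps}$ loses at most $\eps\cdot\opt$, and we try all residues. Each maximal run of consecutive undeleted classes forms a \emph{cluster}, and we ignore empty clusters. If $D^-$ and $D^+$ are the smallest and largest deadlines of a cluster, then $D^+\le\delta^{-1/\eps}D^-$. Moreover, every deadline in an earlier cluster is at most $\delta D^-$.

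\paragraph{Solving one cluster.} Let $u=\delta D^-/n$. On the root and the clients of the cluster, use the metric $\lceil d(x,y)/u\rceil$ and the deadlines $\lfloor D_v/u\rfloor+n$. Shortcut the optimal route to the clients of this cluster that it reaches on time. This route meets the new deadlines, since rounding adds less than one unit to each of its at most $n$ edges.

The new distances are $O(n\delta^{-1-1/\eps})$, so Theorem~\ref{thm:main} runs within the claimed time bound. Measured in the original metric, the route that it returns reaches each client $v$ that it serves by time $D_v+nu\le(1+\delta)D_v$. We stop this route at the last such client and return to $r$. The round trip takes at most $4D^+$ time units.

\paragraph{Concatenation.} We perform the round trips in increasing order of deadlines. The trip for a cluster is delayed by at most $4D^-(\delta+\delta^2+\cdots)\le8\delta D^-$. Hence each of its served clients is reached by time $(1+9\delta)D_v$. The total profit is at least $(1-\eps)\opt/(4+\eps)$, and rescaling $\eps$ completes the proof. \qed

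\subsection{Proof of Theorem~\ref{thm:windows}}

We delete every client with $d(r,v)>D_v$, so that the largest profit $p_{\max}$ is at most $\opt$. Replacing each client $v$ by $\lfloor2np_v/p_{\max}\rfloor$ unit-profit copies loses a factor of at most $2$.

Let $J=\lceil\log H\rceil$. The window sizes $D_v-R_v+1$ fall into $O(\log H/\log\log H)$ ranges $[x,Jx)$, where $x$ is a power of $J$. We solve each range separately and return the best result. It therefore suffices to give a constant ratio when all window sizes lie in $[x,Jx)$.

\paragraph{Forming legs.} We use the shifting idea of \citet{FW12}. Fix an optimal walk, reduced to $(r,0)$ and one timely stop at each client that it serves. Let $y=\lceil x/2\rceil$, and partition time into \emph{cells} of $y$ consecutive integers. Every window contains at least $2y-1$ integers. Hence the window of a served client contains the cell of its stop, the next cell, or the previous cell. One of these three cases covers at least a third of the served clients, and we delete the stops at all other clients.
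\begin{itemize}
\item \emph{Own cell.} The client stops within each cell form a leg. This leg lies within the window of each of its clients, and so it secures them.

\item \emph{Next cell.} We delay all client stops by $y$, and proceed as in the first case.

\item \emph{Previous cell.} We apply Lemma~\ref{lem:segments} with $\eps=1/2$, and move each interval $I$ earlier by $\min\{s_I,y\}$. The stops of $I$ that came from the same cell form a leg. This leg starts no earlier than the beginning of the previous cell, which gives the first inequality in \eqref{eq:secure}. Its excess is at most $s_I$ and at most $y$. The computation in \eqref{eq:shift}, with $\min\{s_I,y\}$ in place of $s_I$, then gives the second inequality.
\end{itemize}
In each case, we obtain a plan that secures at least a sixth of the optimal number of clients. Every leg comes from a single cell and has been moved by at most $y$. Therefore, any $2Jx\le4Jy$ consecutive time units meet only $O(J+\log H)=O(\log H)$ legs.

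\paragraph{Combining blocks.} We partition time into \emph{blocks} of $2Jx$ consecutive integers, and try all offsets. For a uniformly random offset, each window lies within a single block with probability at least $1/2$. Hence, for some offset, this holds for at least half of the secured clients. We assign to each block the clients whose windows it contains. These client sets are disjoint. By (L2), the part of our plan within a block is a plan with $O(\log H)$ legs that still secures the plan's clients assigned to this block.

For each block and each feasible pair of first and last stops within it, we call the oracle of Corollary~\ref{cor:log} on the clients assigned to the block. We then select at most one returned walk per block, so that each selected walk can be reached in time from the preceding one, or from $(r,0)$. Among such selections, we maximize the total number of assigned clients served. This is a longest-path problem in an acyclic graph of polynomial size. The first and last stops of our plan in each block give one feasible selection, whose value is at least a $1/(12(4+\eps))$ fraction of the optimum. \qed

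\end{document}
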